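\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\sP}{\mathsf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\F}{\mathscr F}
\newcommand{\cZ}{\mathscr Z}
\newcommand{\vep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Step}[1]{\medskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
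\DeclareMathOperator{\supp}{supp}

\title{\bf Phase diffusion and volume-order relaxation of low-temperature Villain models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Langevin dynamics of the Villain model on a box of side $L$ in dimension $d\ge3$, at a fixed low temperature. We prove a weak Poincar\'e inequality with a constant of the optimal order $L^d$, which improves to $L^{2+\vep}$ for rotation-invariant observables. It follows that the magnetization converges, on the time scale $L^d$, to a Brownian motion on a circle, and that the dynamics mixes in polynomial time from a typical configuration.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
The Villain model \cite{Villain} is the nearest-neighbor plane rotator model whose edge weight is the heat kernel of the circle. It is a standard example of a broken continuous symmetry: in dimension $d\ge3$ it orders at low temperature \cite{FS82}, and the static correlations of the ordered phase are known in detail \cite{DW}. This paper is about the way in which the ordered phase evolves in time.

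Fix $d\ge3$. Let $\Lambda=\{1,\dots,L\}^d$ and $N=L^d$, and let $E$ be the set of positively oriented nearest-neighbor edges of $\Lambda$. The Villain measure with free boundary conditions is the probability measure on $(\R/2\pi\Z)^\Lambda$ given by
\begin{equation}\label{def:mu}
\mu(d\theta)=e^{-V(\theta)}d\theta\ \propto\ \prod_{e\in E}\Big(\sum_{k\in\Z}e^{-\frac\beta2(\nabla_e\theta+2\pi k)^2}\Big)d\theta .
\end{equation}
The Langevin dynamics $d\theta_t(x)=-\partial_xV(\theta_t)\,dt+\sqrt2\,dB_t(x)$ is reversible for $\mu$. We write $(T_t)$ for its semigroup, and
\[
\cE(f)=\sum_{x\in\Lambda}\mu\big(|\partial_xf|^2\big),\qquad
M(\theta)=\frac1N\sum_{x\in\Lambda}e^{i\theta(x)},\qquad M_*=\mu\big(|M|^2\big)^{1/2}
\]
for its Dirichlet form, the magnetization, and the typical length of the magnetization. A function is \emph{invariant} if it does not change when all spins are rotated by the same angle.

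A broken continuous symmetry is expected to slow the dynamics down only polynomially. The internal degrees of freedom should equilibrate in a time of order about $L^2$, after which the direction of $M$ should diffuse on the time scale $L^d$. In mean field this is well understood. Bertini, Giacomin and Poquet \cite{BGP} proved the Brownian limit for mean-field rotators, and Becker and Menegaki \cite{BM} showed that mean-field $O(n)$ models with $n\ge2$ relax in a time at most linear in the number of spins. For lattice $O(n)$ models, Caputo, Ott and Shapira \cite{COS} conjecture a relaxation time $O(L^d)$ at fixed temperature, and point out that even a polynomial bound is a difficult open problem. Their theorems concern $d=1$. They also give a heuristic derivation of phase diffusion when $\beta$ grows with $L$, so that the angles can be lifted to $\R$. At fixed $\beta$ there is no such lift, because vortices have positive density.

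Our first main result, Theorem~\ref{thm:wpi}, gives the conjectured order for the Villain model in the form of a weak Poincar\'e inequality (see \cite{RW,HMRW} for this notion). Given $\vep,A>0$, if $\beta$ is a large enough constant, then for all large $L$,
\begin{equation}\label{intro:wpi}
\Var_\mu(f)\le L^d\,\cE(f)+L^{-A}\|f\|_\infty^2 ,
\end{equation}
and $L^d$ can be replaced by $L^{2+\vep}$ if $f$ is invariant. The constant $L^d$ is sharp up to a factor $1-O(1/\beta)$. As a consequence, the dynamics started from a $\mu$-typical configuration mixes in total variation by time $L^{d+2+\vep}$ (Theorem~\ref{thm:tv}).

Our second main result, Theorem~\ref{thm:bm}, establishes phase diffusion. There are explicit time scales $t_L=(\frac12+O(1/\beta))L^d$ such that, for the stationary dynamics,
\begin{equation}\label{intro:bm}
\big(M(\theta_{t_Lt})/M_*\big)_{t\ge0}\xrightarrow[L\to\infty]{\rm(d)}\big(e^{i(\Theta+W_t)}\big)_{t\ge0},
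\end{equation}
where $W$ is a standard Brownian motion and $\Theta$ is an independent uniform angle. This is a limit of the type considered in the finite systems scheme of Cox and Greven \cite{CG}. To our knowledge, neither a polynomial bound like (\ref{intro:wpi}) nor a limit like (\ref{intro:bm}) was known in the ordered phase of any nearest-neighbor model with a compact continuous symmetry at fixed temperature.

These results do not prove the conjecture of \cite{COS} as it is stated there. We treat the Villain weight and not the cosine weight. Also, the additive term in (\ref{intro:wpi}) allows traps of very small measure, so we make no claim about the worst-case spectral gap. We do not prove that $t_L/L^d$ converges.

The proofs rest on the classical decomposition of $\mu$ into a Gaussian spin wave and an independent Coulomb gas of vortices (see Garban and Sep\'ulveda \cite{GS}). The main work is to show that the vortex gas satisfies a weak Poincar\'e inequality with constant $L^\vep$ (Theorem~\ref{thm:gas}). There are two obstacles.

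First, small vortex loops interact as dipoles, and this interaction is not absolutely summable. We take two independent copies of the gas and condition on their sum and on the unoriented components of their difference. Galanis and \v Stefankovi\v c \cite{GSt} use such switchings to prove weak Poincar\'e inequalities for short-range discrete models, where the orientations have a product structure. Here the orientations form an Ising model with dipolar couplings. We decouple it by an auxiliary log-concave field, as in Bauerschmidt and Bodineau \cite{BB}. The couplings are not small, and log-concavity is proved by induction over a hierarchy of clusters of the kind introduced by Fr\"ohlich and Spencer \cite{FS81}.

Second, a typical configuration contains vortex structures with energy of order $\log L$. To get the exponent $\vep$, we must remove them across barriers that are only a small fraction of that energy. We do so by dilation, a lattice form of Derrick's scaling argument \cite{Derrick}, after selecting the structure in such a way that it hardly interacts with the remaining vortices while it shrinks.

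\paragraph{Organization of the paper}
Section~\ref{sec:vortex} introduces the vortex gas and compares its Dirichlet form with $\cE$. Section~\ref{sec:pairs} treats pairs of configurations and reduces the variance to local variances. These are bounded in Section~\ref{sec:gas}. The results on the Langevin dynamics are stated and proved in Section~\ref{sec:main}. Section~\ref{sec:polymer} contains the proof of a static estimate, Proposition~\ref{prop:polymer}, by classical methods.

\section{Spin waves and vortices of Villain models}\label{sec:vortex}
Throughout, $C$ denotes a constant that depends only on $d$ and may change from line to line; numbered constants also depend only on $d$. We take $\beta$ large, and then $L$ large depending on all other parameters. The symbols $O(1)$ and $o(1)$ refer to $L\to\infty$. Distances are in the sup norm, $B(x,r)$ is the closed ball, and an edge or plaquette is located at its center. We write $\|\cdot\|$ and $\ip\cdot\cdot$ for Euclidean norms and inner products. For $U\subset\Lambda$, let $E(U)$ be the set of edges with an endpoint in $U$.

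A $1$-form is a function on $E$, and its curl $\dd m$ is a function on plaquettes, with $\|\dd m\|^2\le4d\|m\|^2$. Since the box is contractible, the curl-free $1$-forms are the gradients, over $\R$ and over $\Z$, and $\cQ=\dd\Z^E$ is the set of all closed integer $2$-forms. Let $\Pi$ be the orthogonal projection of $\R^E$ onto the gradients, and let $\sP=I-\Pi$. Put
\[
K=4\pi^2\beta,\qquad \tau=\frac{K}{16d}.
\]
For $q=\dd m$ and $q'=\dd m'$, where $m,m'$ may be real, define
\[
\ip q{q'}_*=K\ip{\sP m}{\sP m'},\qquad H(q)=\tfrac12\ip qq_*\ \ge\ 2\tau\|q\|^2 .
\]
The \emph{vortex gas} is the probability measure $\nu\propto e^{-H}$ on $\cQ$. Its Metropolis Dirichlet form is
\begin{equation}\label{def:D}
\cD(G)=\sum_{e\in E}\sum_{q\in\cQ}\min\{\nu(q),\nu(q+\dd\delta_e)\}\,\big(G(q+\dd\delta_e)-G(q)\big)^2 .
\end{equation}

Let $\phi$ be the sum of a centered Gaussian field on $\Lambda$, with zero spatial average and $\Cov(\nabla\phi)=\Pi/\beta$, and an independent constant uniform on $[0,2\pi)$. For $m\in\Z^E$, let $s_m$ be the function with zero average and $\nabla s_m=\Pi m$. The law of $\phi-2\pi s_m$ modulo $2\pi$ depends only on $\dd m$.

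\begin{prop}\label{prop:lift}
{\rm(1)} If $q=\dd m$ has law $\nu$ and $m$ is independent of $\phi$, then $\phi-2\pi s_m$ has law $\mu$.

\noindent{\rm(2)} Let $f$ be smooth and invariant, and put $G(\dd m)=\E f(\phi-2\pi s_m)$. For $\beta\ge1$,
\[
\Var_\mu(f)\le\Var_\nu(G)+L^2\cE(f),\qquad \cD(G)\le e^KL^2\cE(f).
\]
\end{prop}
\begin{proof}
Expand the product in (\ref{def:mu}) as a sum over $m\in\Z^E$. Summing over the $m$ with a given curl unfolds the integral over $\theta$ to an integral over $\R^\Lambda/2\pi\Z\1$. Part (1) then follows from
$\|\nabla\theta+2\pi m\|^2=\|\nabla(\theta+2\pi s_m)\|^2+4\pi^2\|\sP m\|^2$.

Let $v(q)$ be the variance of $f(\phi-2\pi s_m)$ for fixed $m$. The graph Laplacian of $\Lambda$ has gap at least $L^{-2}$, so the Gaussian Poincar\'e inequality gives $\nu(v)\le L^2\cE(f)$. This proves the first bound. By the Cameron--Martin formula,
\[
G(q+\dd\delta_e)-G(q)=\Cov\big(f(\phi-2\pi s_m),X_e\big),\qquad X_e=e^{-2\pi\beta\nabla_e\phi-K\Pi_{ee}/2}.
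\]
We have $\Cov(X_e,X_{e'})=e^{K\Pi_{ee'}}-1$. Every entrywise power of $\Pi$ is a compression of a tensor power of $\Pi$ and has norm at most $1$. Hence this covariance matrix has norm at most $e^K$, and $\sum_e(G(q+\dd\delta_e)-G(q))^2\le e^Kv(q)$.
\end{proof}

Two plaquettes are adjacent if they are faces of a common three-dimensional cell. A \emph{polymer} is a nonzero $\gamma\in\cQ$ with connected support. The restrictions of $q\in\cQ$ to the components of its support are closed, and we call them the polymers of $q$. We write $\psi\preceq q$ if $\psi$ is the sum of some of the polymers of $q$. The \emph{weight} of $\psi$ is $|\psi|=\sum_p|\psi_p|$. At most $C^n$ polymers of weight $n$ contain a given plaquette.

\begin{prop}\label{prop:peierls}
Let $q=\dd m$ and $q'$ be independent with law $\nu$. For $c\in\R^E$ and $\psi\in\cQ$,
\[
\E e^{\ip c{\sP m}}\le e^{\|c\|^2/2K},\qquad
\mathbb P(\psi\preceq q)\le e^{-2\tau|\psi|},\qquad
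\mathbb P(\psi\preceq q-q')\le e^{-\tau|\psi|}.
\]
\end{prop}
\begin{proof}
By Poisson summation, a Gaussian sum over a translate of the lattice $\sP\Z^E$ is largest for the lattice itself. Completing the square gives the first bound, and hence $\E e^{t\ip\psi q}\le e^{2dt^2\|\psi\|^2/K}$. If $\psi\preceq D$, then $\ip\psi D=\|\psi\|^2\ge|\psi|$. Apply Markov's inequality with $t=K/4d$ for $D=q$, and with $t=K/8d$ for $D=q-q'$.
\end{proof}

The next proposition says that polymers are local dipoles and that weak fields polarize them very little. Its proof is deferred to Section~\ref{sec:polymer}.

\begin{prop}\label{prop:polymer}
{\rm(1)} Each polymer $\gamma$ is the curl of some $m_\gamma\in\Z^E$ which is supported within distance $C|\gamma|$ of every plaquette of $\gamma$ and satisfies $\|m_\gamma\|_1\le(2|\gamma|)^C$ and $m_{-\gamma}=-m_\gamma$. Moreover,
\begin{equation}\label{bessel}
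\sum_{\gamma:\,|\gamma|=n}\ip c{m_\gamma}^2\le C^n\|c\|^2,\qquad c\in\R^E,\ n\ge1 .
\end{equation}
{\rm(2)} Let $t$ be a real function on polymers with $t(-\gamma)=-t(\gamma)$ and $|t(\gamma)|\le\tau|\gamma|$. For large $\beta$,
\[
\nu\Big(\exp\sum_{\gamma\preceq q}t(\gamma)\Big)\le\exp\sum_\gamma e^{-\tau|\gamma|/2}\,t(\gamma)^2 ,
\]
where both sums run over polymers.
\end{prop}

\section{Pairs of vortex configurations and dipolar Ising models}\label{sec:pairs}
For a nonempty set $X$ of plaquettes, let $\mathsf s(X)$ be the minimum, over all trees with vertex set $X$, of the sum of $\log(2+|p-p'|)$ over the edges $pp'$ of the tree. Choose $C_1$ so that $\sum_{p'\ne p}(2+|p-p'|)^{-C_1}\le1/8$. There are at most $4^n$ rooted plane trees with $n$ edges, so
\begin{equation}\label{trees}
\sum_{X\ni p}e^{-C_1\mathsf s(X)}\le2 .
\end{equation}
Put $\kappa=C_0\log K$, with $C_0$ chosen in the next proposition. A nonzero $\psi\in\cQ$ is a \emph{clump} if $\mathsf s(\supp\psi)\le\kappa|\psi|$. Every polymer is a clump. We call $D\in\cQ$ \emph{$n$-tame} if every clump $\psi\preceq D$ has weight at most $n$.

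\begin{prop}\label{prop:ising}
There is $C_0$ such that the following holds for large $\beta$, large $L$ and $K\le n\le\log L$. Let $D$ be $n$-tame with polymers $(\gamma_i)_{i\in I}$, and let
\[
\pi(\sigma)\propto\exp\Big(-\tfrac12H\Big(\sum_i\sigma_i\gamma_i\Big)\Big),\qquad\sigma\in\{-1,1\}^I .
\]
Then there is a partition $(I_x)_{x\in\Lambda}$ of $I$ into possibly empty sets, with $\supp\gamma_i\subset B(x,n^{C_0})$ for $i\in I_x$, such that for every function $g$,
\[
\Var_\pi(g)\le2\sum_x\pi(\Var_xg),\qquad\text{where }\ \Var_xg=\Var_\pi\big(g\,\big|\,\sigma_i,\ i\notin I_x\big).
\]
The partition does not depend on the orientations of the $\gamma_i$.
\end{prop}

The proof needs a decay estimate for convex gradient fields. Let $U\subset\Lambda$ have diameter at most $L/2$. Let $\sP_U$ be the orthogonal projection of $\R^{E(U)}$ onto the orthogonal complement of $\{\nabla\varphi:\supp\varphi\subset U\}$. For a function $\cH$ on $\R^{E(U)}$, put
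\begin{equation}\label{def:Phi}
\Phi(y)=-\log\int_{\R^U}e^{-\cH(y+\nabla\varphi)}d\varphi,\qquad y\in\R^{E(U)},
\end{equation}
where $\varphi$ is extended by zero. A prime on $\Phi$ or $\cH$ denotes the Euclidean gradient.

\begin{lem}\label{lem:decay}
There is $\alpha=\alpha(d)>0$ with the following property. Let $\rho\ge1$ and $\cH(z)=\frac12\|z\|^2-\sum_jF_j(z)$, where the $F_j$ are smooth, convex, and depend on disjoint sets $E_j\subset E(U)$ of diameter at most $\rho$. Suppose that their Hessians have norm at most $\mathsf M$ and satisfy
$\mathrm{Hess}\,F_j[\nabla u,\nabla u]\le\frac12\|\nabla u\|_{E_j}^2$ for all $u\in\R^\Lambda$.
Let $x_0\in\Lambda$ and $R\ge16\rho$ satisfy $\Lambda\cap B(x_0,2R)\subset U$, and let $h$ be a $1$-form supported in $B(x_0,\rho)$. Then for all $y$ and $u$,
\[
\big|\ip{\Phi'(y+h)-\Phi'(y)}{\nabla u}\big|\le C(1+\mathsf M)(\rho/R)^\alpha\,\|h\|\,\|\nabla u\|_{E(U)} .
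\]
\end{lem}
\begin{proof}
Put $r(x)=\rho+|x-x_0|$ and $w=r^\alpha$. A function $v$ supported in $U$ vanishes on at least one of any two opposite faces of $\Lambda$. Reflecting it across the other faces and using Hardy's inequality on $\Z^d$, $d\ge3$, we get $\|v/r\|\le C\|\nabla v\|$. Applied to $wv$, this gives $\|wv/r\|\le C\|w\nabla v\|+C\alpha\|wv/r\|$. So for small $\alpha$ we have $\|wv/r\|\le C\|w\nabla v\|$, and therefore
\begin{equation}\label{agmon}
\big\|w^{-1}\nabla(w^2v)-w\nabla v\big\|\le C\alpha\|w\nabla v\| .
\end{equation}

We use the coupling of Funaki and Spohn \cite{FuS}. Run the Langevin diffusions for the two probability measures on $\R^U$ that occur in $\Phi(y+h)$ and $\Phi(y)$, each from equilibrium, with the same noise. Let $v_t$ be their difference. The difference of the two values of $\cH'$ is $\mathsf A_t(\nabla v_t+h)$, where $I-\mathsf A_t$ is a direct sum of averaged Hessians of the $F_j$. Thus
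\begin{gather*}
\Phi'(y+h)-\Phi'(y)=\E\,\mathsf A_t(\nabla v_t+h),\\
\frac{d}{dt}\tfrac12\|wv_t\|^2=-\ip{\mathsf A_t(\nabla v_t+h)}{\nabla(w^2v_t)} .
\end{gather*}
On each $E_j$ the weight $w$ varies by a factor at most $2^\alpha$. By (\ref{agmon}) and the Cauchy--Schwarz inequality for each Hessian,
\[
\ip{\mathsf A_t\nabla v}{\nabla(w^2v)}\ge\big(1-C\alpha-2^{\alpha-1}(1+C\alpha)\big)\|w\nabla v\|^2\ge\tfrac14\|w\nabla v\|^2
\]
for small $\alpha$. Since $\mathsf A_th$ is supported in $B(x_0,2\rho)$, the term containing $h$ is at most $C(1+\mathsf M)\rho^\alpha\|h\|\|w\nabla v_t\|$. Integrating in time, we obtain
\begin{equation}\label{weighted}
\limsup_{T\to\infty}\frac1T\int_0^T\E\|w\nabla v_t\|^2dt\le C(1+\mathsf M)^2\rho^{2\alpha}\|h\|^2 .
\end{equation}

Now $\Phi'$ is orthogonal to the gradients of functions supported in $U$. So we may replace $u$ by $\tilde u=(1-\omega)(u-\bar u)$, where $\bar u$ is the average of $u$ over $\Lambda\cap B(x_0,2R)$ and $\omega$ is a $2/R$-Lipschitz cutoff equal to $1$ on $B(x_0,R/2)$ and to $0$ off $B(x_0,R)$. The Poincar\'e inequality in a box gives $\|\nabla\tilde u\|_{E(U)}\le C\|\nabla u\|_{E(U)}$. The support of $\nabla\tilde u$, and every $E_j$ that meets it, lie outside $B(x_0,R/4)$. Hence
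\[
|\ip{\mathsf A_t(\nabla v_t+h)}{\nabla\tilde u}|\le CR^{-\alpha}\|w\nabla v_t\|\,\|\nabla u\|_{E(U)} .
\]
Take expectations, average over $t$, and use (\ref{weighted}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ising}]
Put $b_i=\sqrt{K/2}\,m_{\gamma_i}$, so that $\pi(\sigma)\propto\exp(-\frac12\|\sP\sum_i\sigma_ib_i\|^2)$. Let $r_k=K^{a^k}$ for $k\ge0$, where $a=a(d)\ge4$ is chosen in Step 2.

\Step1 We sort the polymers into separated regions. Let $X_0=\supp D$. For $k\ge1$, link two plaquettes of $X_{k-1}$ if their distance is at most $r_k$. The resulting components on which $D$ has weight at most $r_{k-1}$ are the \emph{clusters of level $k$}, and $X_k$ is what remains when they are removed. Every component is a union of supports of polymers.

Let $Y$ be a component at stage $k$, of weight $n_Y$. For each $j<k$ it is a union of components that survived stage $j$, and there are at most $n_Y/r_{j-1}$ of these. Building a spanning tree one stage at a time gives
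\[
\mathsf s(Y)\le n_Y\Big(\log(2+r_1)+\sum_{j\ge1}\frac{\log(2+r_{j+1})}{r_{j-1}}\Big)\le\kappa\, n_Y
\]
if $C_0$ is large. So $D\1_Y$ is a clump, and $n_Y\le n$. Hence $X_{k_*}=\varnothing$, where $k_*$ is the first index with $r_{k_*-1}\ge n$. Note that $r_{k_*}\le n^{a^2}$.

We define families $\cU_k$ of subsets of $\Lambda$, called regions, starting with $\cU_0=\varnothing$. For a cluster $Y$ of level $k$, take the set of vertices within distance $r_k/4$ of $Y$, and let $U_Y$ be its union with all regions of $\cU_{k-1}$ within distance $2$ of it. We say that these regions are absorbed. The polymers of $U_Y$ are those of $Y$ and those of the absorbed regions. The family $\cU_k$ consists of the sets $U_Y$ and the unabsorbed regions of $\cU_{k-1}$.

Each $U_Y$ lies within distance $r_k/3$ of $Y$. By induction, the regions of $\cU_k$ have diameter at most $r_k^2$ and mutual distances greater than $2$, and $\supp b_i\subset E(U)$ whenever $\gamma_i$ is a polymer of $U$. We choose one vertex $x$ in each region of $\cU_{k_*}$ and let $I_x$ index its polymers. The support condition holds if $C_0\ge2a^2+1$.

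\Step2 For a region $U$, let $\zeta_U=\sP_U\sum\sigma_ib_i$, the sum being over its polymers, and put
\[
F_U(y)=\log\sum\exp\big(\ip y{\zeta_U}-\tfrac12\|\zeta_U\|^2\big),
\]
the sum being over the signs of these polymers. Let $\pi^U_y$ be the corresponding probability measure on the signs. The Hessian of $F_U$ is the covariance of $\zeta_U$ under $\pi_y^U$. We claim that for $U\in\cU_k$ and all $y,u$,
\begin{equation}\label{claim}
\Var_{\pi_y^U}\ip{\nabla u}{\zeta_U}\le\delta_k\|\nabla u\|_{E(U)}^2,\qquad \delta_k=\tfrac12-2^{-k-1}.
\end{equation}
By induction it suffices to treat $U=U_Y$ with $Y$ of level $k$. Define $\cH(z)=\frac12\|z\|^2-\sum_{U'}F_{U'}(z)$, where $U'$ runs over the absorbed regions. The sets $E(U')$ are disjoint, so
\begin{equation}\label{mixture}
e^{-\cH(z)}=\sum_{\sigma''}\exp\Big(-\tfrac12\Big\|z-\sum_{U'}\zeta_{U'}\Big\|^2\Big),
\end{equation}
where $\sigma''$ denotes the signs in those regions. Let $\sigma'$ denote the signs of the polymers of $Y$, and let $b'=\sum\sigma'_ib_i$. Since $\sP_U\sP_{U'}=\sP_U$ on $\R^{E(U')}$, Gaussian integration in (\ref{def:Phi}) gives
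\[
\Phi(y-b')=\text{const}-\log\sum_{\sigma''}\exp\big(-\tfrac12\|\sP_Uy-\zeta_U\|^2\big).
\]
The form $\xi=\sP_U\nabla u$ is again the restriction of a gradient. With $Z=\ip\xi{\zeta_U}=\ip{\nabla u}{\zeta_U}$, and moments taken under $\pi^U_y$,
\begin{equation}\label{derivs}
\partial_\xi\Phi(y-b')=\ip\xi y-\E[Z|\sigma'],\qquad
\partial_\xi^2\Phi(y-b')=\|\xi\|^2-\Var(Z|\sigma').
\end{equation}
We have $\|t\xi+\nabla\varphi\|^2\ge t^2\|\xi\|^2$ for $\varphi\in\R^U$. So, by the induction hypothesis,
\[
(t,\varphi)\mapsto\cH(y-b'+t\xi+\nabla\varphi)-\tfrac12(1-\delta_{k-1})t^2\|\xi\|^2
\]
is convex. Marginals of log-concave functions are log-concave, and thus (\ref{derivs}) yields $\Var(Z|\sigma')\le\delta_{k-1}\|\xi\|^2$.

To see how $\E[Z|\sigma']$ changes when one sign $\sigma_i'$ is flipped, use (\ref{derivs}) and Lemma~\ref{lem:decay} with $h=\pm2b_i$, $x_0$ a vertex of $\gamma_i$, $\rho=r_{k-1}^3$ and $R=r_k/10$. An absorbed region has at most $Cr_{k-1}^{2d}$ polymers, all weights involved are at most $r_{k-1}$, and $K\le r_{k-1}$. Hence $\mathsf M$ and $\|h\|$ are at most $r_{k-1}^C$, with $C$ independent of $a$. As $Y$ has at most $r_{k-1}$ polymers, the oscillation of $\E[Z|\sigma']$ is at most $r_{k-1}^{C-a\alpha}\|\xi\|$. Fix $a$ so that this exponent is at most $-1$. Then $\Var(\E[Z|\sigma'])\le2^{-k-1}\|\xi\|^2$, and (\ref{claim}) follows.

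\Step3 Now let $\cH(z)=\frac12\|z\|^2-\sum_UF_U(z)$, with $U$ running over $\cU_{k_*}$. Sample $z$ from the density proportional to $e^{-\cH}$ on the space of all gradients, and then sample $\sigma$ from $\bigotimes_U\pi_z^U$. As in (\ref{mixture}), the joint weight is $\exp(-\frac12\|z-\sum_U\zeta_U\|^2)$. Since $\sP\sum_U\zeta_U=\sP\sum_i\sigma_ib_i$, the law of $\sigma$ is $\pi$.

Let $v_U$ be the conditional variance of $g$ given $z$ and the signs outside $U$, and let $\bar g(z)=\E[g|z]$. The Efron--Stein inequality gives $\E\Var(g|z)\le\sum_U\E v_U$. The derivative of $\bar g$ in the direction $\nabla u$ is $\sum_U\Cov(g,\ip{\nabla u}{\zeta_U}\,|\,z)$, so (\ref{claim}) gives $\|\bar g'(z)\|^2\le\frac12\sum_U\E[v_U|z]$. Also by (\ref{claim}), $\cH$ is $\frac12$-strongly convex on gradients. The Brascamp--Lieb inequality \cite{BL} therefore gives $\Var(\bar g)\le\sum_U\E v_U$. Finally, dropping the conditioning on $z$ can only increase $\E v_U$.
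\end{proof}

We record two consequences for use in the next section. Let $\F$ be generated by the values of $q$ on a fixed, possibly empty, set of plaquettes. Sample these values under $\nu$, and complete them independently to two configurations $q,q'$ with the conditional law. Let $\cZ\supset\F$ be generated by $q+q'$ and the unoriented polymers $\{\pm\gamma_i\}$ of $q-q'$.

\begin{cor}\label{cor:pairs}
Let $K\le n\le\log L$ and let $G$ be bounded. On the event that $q-q'$ is $n$-tame,
\[
\E\big[(G(q)-G(q'))^2\,\big|\,\cZ\big]\le8\sum_x\E\big[\Var_xG(q)\,\big|\,\cZ\big].
\]
\end{cor}
\begin{proof}
Write $q-q'=\sum\sigma_i\gamma_i$. Flipping $\sigma_i$ exchanges the values of $q$ and $q'$ on $\supp\gamma_i$ and keeps both in $\cQ$. Since $H(q)+H(q')=\frac12H(q+q')+\frac12H(q-q')$, the law of $\sigma$ given $\cZ$ is $\pi$. Replacing $\sigma$ by $-\sigma$ exchanges $q$ and $q'$, so the left-hand side is at most $4\Var_\pi G(q)$.
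\end{proof}

\begin{cor}\label{cor:local}
There is $C_2$ such that the following holds with $\ell_1=(\log L)^{C_2}$ and $L$ large. If $\psi\in\cQ$ and $|\psi|\le\log L$, then there are $m\in\Z^E$ and $f\in\R^\Lambda$, supported within distance $\ell_1/4$ of $\supp\psi$, such that $z=m+\nabla f$ satisfies $\dd z=\psi$ and $\|\Pi z\|\le1$.
\end{cor}
\begin{proof}
For each polymer $\gamma$ of $\psi$, apply Lemma~\ref{lem:decay} with $\cH(z)=\frac12\|z\|^2$, $h=m_\gamma$, $x_0$ a vertex of $\gamma$, $\rho=C\log L$, $R=\ell_1/10$ and $U=\Lambda\cap B(x_0,2R)$. Then $\Phi'=\sP_U$, so $\|\Pi\sP_Um_\gamma\|\le(\log L)^C\ell_1^{-\alpha}$. Let $z$ be the sum of the forms $\sP_Um_\gamma$.
\end{proof}

\section{Weak Poincar\'e inequality for the vortex gas}\label{sec:gas}
This section is devoted to the following theorem.

\begin{thm}\label{thm:gas}
For all $\vep,A>0$ there is $\beta_0=\beta_0(d,\vep,A)$ such that, for $\beta\ge\beta_0$, large $L$, and every bounded $G:\cQ\to\R$,
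\[
\Var_\nu(G)\le L^\vep\,\cD(G)+L^{-A}\|G\|_\infty^2 .
\]
\end{thm}

We first show that an isolated vortex structure can be removed with almost no increase of energy.

\begin{lem}\label{lem:shrink}
Let $\delta\in(0,1)$, and let $Q\subset\Lambda$ be a box with at most $\ell$ vertices on each side, where $2\le\ell\le L/2$ is an integer. Let $z=m+\nabla f$, with $f$ supported in $Q$ and $m\in\Z^E$ supported in $E(Q)$. Then there are $1$-forms $z=z_0,z_1,\dots,z_T$ supported in $E(Q)$, with $T\le(\ell+\|z\|)^C$ and $\dd z_T=0$, such that
\[
\dd z_{t+1}-\dd z_t\in\{0\}\cup\{\pm\dd\delta_e:e\in E(Q)\},\qquad \|z_t\|^2\le(1+\delta)\|z\|^2+C\delta^{-d}.
\]
\end{lem}
\begin{proof}
First move each $z(e)$ into $(-\frac12,\frac12]$ by unit steps, which do not increase the norm. The result is the principal value of $\nabla f$ modulo $1$, with squared norm
\[
\mathcal I(f)=\sum_e\operatorname{dist}(\nabla_ef,\Z)^2\le C\ell^d .
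\]
Changing $f$ at one vertex changes the principal value by a gradient plus a bounded integer form on the edges at that vertex. This takes at most $C$ steps of the allowed kind, during which the squared norm increases by at most $C$. If $\mathcal I(f)<1/4$, the principal value has zero curl. It is therefore enough to halve $\mathcal I$ by at most $\ell^{d+1}$ single-vertex changes in $Q$, never exceeding $(1+\delta)\mathcal I(f)+C\delta^{-d}$, and to repeat this $C\log\ell$ times.

After reflections and a translation, $Q$ has its lower corner at the origin and touches no upper face of $\Lambda$. Let $\Omega=\prod_i\Omega_i$, where $\Omega_i=\{0,1,\dots\}$ if $Q$ touches the $i$th lower face, and $\Omega_i=\Z$ otherwise. A function supported in $Q$ has the same energy $\mathcal I$ on $\Omega$ as on $\Lambda$. For $\lambda\in[1,2]$ and $u\in[0,\lambda)^d$, the map $S(x)=\lfloor\lambda x+u\rfloor$ is an injection of $\Omega$ into itself, and $f\circ S$ is supported in $Q$.

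The map $S$ sends an edge to a segment of length $1$ or $2$. By Cauchy--Schwarz, the energy of $f\circ S$ on the edge is at most that length times the energy of $f$ on the segment. Take $u$ uniform, and fix an edge $e$ of $\Omega$. Each of its $d-1$ transverse coordinates is attained by $S$ with probability $1/\lambda$. If it joins $k$ to $k+1$ in its own direction, the expected length of the segment covering it in that direction is at most
\[
\frac1\lambda\int_{k+1-\lambda}^{k+1}\big(\lfloor y+\lambda\rfloor-\lfloor y\rfloor\big)dy=\frac{3\lambda-2}\lambda .
\]
So for each $\lambda$ we can choose $u$ with
\begin{equation}\label{dilate}
\mathcal I(f\circ S)\le(3\lambda-2)\lambda^{-d}\,\mathcal I(f).
\end{equation}
Because $d\ge3$, this factor is at most $1$, and it is at most $1/2$ at $\lambda=2$. At $\lambda=1$ the map $S$ is the identity.

Let $\lambda$ run through $1,1+1/\ell,\dots,2$. It remains to pass from $f\circ S$ to $f\circ S'$ for two consecutive maps. We have $|S-S'|\le5$ on $Q$ and its neighbors. Tile $\Z^d$ by cubes of side $r$, and consider any function that equals $f\circ S$ on some cubes and $f\circ S'$ on the others. Its energy on an edge $xy$ between two cubes is at most $C$ times the energy of $f$ in $B(S(x),8)$. By averaging over shifts, we can choose the tiling so that these bounds sum to at most $C\mathcal I(f)/r$.

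Now switch the cubes one at a time, starting with those whose internal energy decreases. The total internal energy then never exceeds the larger of its initial and final values, which is at most $\mathcal I(f)$ by (\ref{dilate}). Switching a cube one vertex at a time adds at most $Cr^d$. Take $r=\lceil C/\delta\rceil$.
\end{proof}

Fix a vertex $x$. With $\ell_1$ as in Corollary~\ref{cor:local}, put
\[
\ell_0=(\log L)^{C_0},\qquad J=5\lceil\log L\rceil,\qquad Q_j=B(x,\ell_0+j\ell_1),\qquad \ell=\lceil\operatorname{diam}Q_{J+1}\rceil+1 .
\]
Thus $\log L\le\ell\le(\log L)^C$. Let $\F_j$ be generated by the values of $q$ outside $Q_j$, and let $\cD_x$ be the part of (\ref{def:D}) with $e\in Q_{J+1}$.

\begin{lem}\label{lem:block}
Let $\vep\in(0,1/8)$ and $A\ge1$. For $\beta\ge\beta_0(d,\vep,A)$, large $L$, every $x$, and $\|G\|_\infty\le1$,
\[
\nu\big(\Var_\nu(G|\F_0)\big)\le L^{C\vep}\big(\cD_x(G)+L^{-A}\big).
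\]
\end{lem}
\begin{proof}
Put $\delta=\vep/A$. In Steps 1--3 we select a part $\psi$ of $q$ and remove it from a box $Q_j$. In Step 4 we treat the sparse configuration that remains.

\Step1 We define the selection rule. Call $j\in\{1,\dots,J\}$ \emph{clear} for $\psi\in\cQ$ if $|\psi|\le\log L$ and $\psi$ vanishes on $Q_{j+1}\setminus Q_{j-1}$. In that case $\psi^j=\psi\1_{Q_{j-1}}\preceq\psi$. Apply Corollary~\ref{cor:local} to $\psi^j$, and then Lemma~\ref{lem:shrink} in $\Lambda\cap Q_{j-1/2}$. This fixes a path $\chi_t=\dd z_t$ from $\psi^j$ to $0$, of length at most $\ell^C$, with
\begin{equation}\label{pathenergy}
H(\chi_t)\le\tfrac K2\|z_t\|^2\le(1+\delta)H(\psi^j)+O(1).
\end{equation}
The form $z'$ that Corollary~\ref{cor:local} assigns to $\psi-\psi^j$ has support disjoint from that of $z_t$. Hence
\begin{equation}\label{far}
|\ip{\psi-\psi^j}{\chi_t}_*|=K|\ip{\Pi z'}{z_t}|\le K\|z_t\|\le\delta H(\psi^j)+O(1).
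\end{equation}
The states $\chi_t$, for all clear $j$, are called the \emph{tests} of $\psi$. There are at most $\ell^C$ of them.

The \emph{probes} of $\psi$ are the following sets $\cS$ of polymers, each with a price $\mathsf p(\cS)$.
\begin{itemize}
\item[(a)] For each nonempty set $X$ of plaquettes in $Q_J$, the polymers that meet $X$, with price $C_1\mathsf s(X)+C_3\log\ell$.
\item[(b)] For each test $\chi$ of $\psi$ and $n\ge1$, the polymers with $|\gamma|=n$ and $|\ip\gamma\chi_*|>1$, with price $n+C_3\log\ell$.
\end{itemize}
By (\ref{trees}) we can choose $C_3$ so that $\sum_\cS e^{-\mathsf p(\cS)}\le1/2$ for every $\psi$.

Given $q$, start with $\psi=0$. For a probe $\cS$ of the current $\psi$, let $\Gamma$ be the sum of the polymers of $q-\psi$ that belong to $\cS$. If
\begin{equation}\label{greedy}
\sqrt\tau\,|\Gamma|>\mathsf p(\cS)+\sum_{\gamma\in\cS}e^{-\sqrt\tau|\gamma|}
\end{equation}
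for some probe, take the first such probe in a fixed order, replace $\psi$ by $\psi+\Gamma$, and repeat. The procedure stops at some $\psi(q)\preceq q$.

The sum of $e^{-\sqrt\tau|\Gamma|}$ over all $\Gamma$ whose polymers lie in $\cS$ is at most $\exp\sum_{\gamma\in\cS}e^{-\sqrt\tau|\gamma|}$. So the sum of $e^{-2\sqrt\tau|\Gamma|}$ over those that satisfy (\ref{greedy}) is at most $e^{-\mathsf p(\cS)}$. Summing over all possible runs, we find that the set $\Psi$ of outputs satisfies
\[
\sum_{\psi\in\Psi}e^{-2\sqrt\tau|\psi|}\le2 .
\]
Let $\Psi_*=\{\psi\in\Psi:|\psi|\le A\tau^{-1}\log L\}$. For large $\beta$, the last display and Proposition~\ref{prop:peierls} give
\begin{equation}\label{count}
\#\Psi_*\le2L^{2A/\sqrt\tau}\le L^\vep,\qquad\nu\big(\psi(q)\notin\Psi_*\big)\le2L^{-A}.
\end{equation}

\Step2 We show that $q-\psi(q)$ hardly interacts with the tests of $\psi(q)$. By (\ref{bessel}), for every $\chi\in\cQ$,
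\begin{equation}\label{bessel2}
\sum_{|\gamma|=n}\ip\gamma\chi_*^2\le KC^nH(\chi).
\end{equation}
Let $W_\chi(q)$ be the sum of $\ip\gamma\chi_*$ over the polymers of $q$ with $|\ip\gamma\chi_*|\le1$. Proposition~\ref{prop:polymer}(2) and (\ref{bessel2}) give $\nu(e^{\pm\tau W_\chi})\le e^{H(\chi)}$ for large $\beta$. Also $\nu(e^{H(q)-H(q-\chi)})=1$. Call $q$ \emph{good} if $\psi(q)\in\Psi_*$ and if every test $\chi$ of every member of $\Psi_*$ satisfies
\begin{equation}\label{good}
\tau|W_\chi(q)|\le H(\chi)+(A+1)\log L,\qquad H(q)-H(q-\chi)\le(A+1)\log L .
\end{equation}
There are at most $L$ such tests, so $q$ is good with probability at least $1-5L^{-A}$.

Let $q$ be good, let $\psi=\psi(q)$, and let $\chi$ be a test of $\psi$. We claim that
\begin{equation}\label{cross}
|\ip{q-\psi}\chi_*|\le\delta H(\chi)+\tfrac\vep2\log L .
\end{equation}
The polymers of $q-\psi$ with $|\ip\gamma\chi_*|\le1$ contribute at most
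\[
|W_\chi(q)|+|\psi|\le\tau^{-1}\big(H(\chi)+(2A+1)\log L\big).
\]
Among the others, suppose that $k_n$ have weight $n$, and let $\Gamma_n$ be their sum. Since the procedure has stopped, (\ref{greedy}) fails for the probes (b). By (\ref{bessel2}) such a probe has at most $KC^nH(\chi)$ members. For large $\beta$ it follows that $nk_n\le C_3\log\ell+e^{-\sqrt\tau n/2}H(\chi)$, and so
\[
k_n\le2C_3\log\ell\cdot\1_{\{n\le2C_3\log\ell\}}+2e^{-\sqrt\tau n/2}H(\chi).
\]
These polymers have disjoint supports, so each edge lies in the support of at most $Cn^d$ of their primitives $m_\gamma$. Hence $H(\Gamma_n)\le K(2n)^Ck_n$, and
\[
\sum_n|\ip{\Gamma_n}\chi_*|\le2\sum_n\sqrt{H(\Gamma_n)H(\chi)}\le\sqrt K(\log\ell)^C\sqrt{H(\chi)}+\sqrt Ke^{-\sqrt\tau/5}H(\chi).
\]
For large $\beta$ the right-hand side is at most $\frac\delta2H(\chi)+o(\log L)$. This proves (\ref{cross}).

\Step3 Let $\mathcal G_j$ be the event that $q$ is good and $j$ is clear for $\psi=\psi(q)$. On this event put $\eta=q-\psi^j$. By (\ref{pathenergy}), (\ref{far}) and (\ref{cross}),
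\[
|\ip\eta{\chi_t}_*|\le3\delta H(\psi^j)+\vep\log L\quad\text{for all }t .
\]
Taking $t=0$ gives $H(q)-H(\eta)\ge\frac12H(\psi^j)-\vep\log L$. So $H(\psi^j)\le6A\log L$ by (\ref{good}). Therefore, along the whole path from $q$ to $\eta$,
\begin{equation}\label{barrier}
H(\eta+\chi_t)-H(q)\le7\delta H(\psi^j)+2\vep\log L+O(1)\le45\vep\log L .
\end{equation}
For fixed $\psi$ and $t$ the map $q\mapsto\eta+\chi_t$ is injective. By (\ref{count}), (\ref{barrier}) and Cauchy--Schwarz along the path,
\begin{equation}\label{erase}
\nu\big(\1_{\mathcal G_j}(G(q)-G(\eta))^2\big)\le L^{C\vep}\cD_x(G).
\end{equation}

The configuration $\eta$ equals $q$ outside $Q_j$ and equals $q-\psi$ inside $Q_j$. Since (\ref{greedy}) fails for the probes (a), and $\#X\le1+2\mathsf s(X)$, there is $C_4$ such that $\eta\in\cA_0$. Here $\cA_k$ is the set of $\tilde q\in\cQ$ with
\begin{equation}\label{def:Ak}
\sum_{p\in X}|\tilde q_p|\le2^kC_4\tau^{-1/2}\big(\mathsf s(X)+\log\ell\big)\quad\text{for all nonempty }X\subset Q_j .
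\end{equation}
By (\ref{count}) and (\ref{barrier}), the image of $\nu|_{\mathcal G_j}$ under $q\mapsto\eta$ is at most $L^{46\vep}\nu|_{\cA_0}$. Together with (\ref{erase}), this shows that for every $\F_j$-measurable $c_j$,
\begin{equation}\label{reduce}
\nu\big(\1_{\mathcal G_j}(G-c_j)^2\big)\le L^{C\vep}\Big(\cD_x(G)+\nu\big(\1_{\cA_0}(G-c_j)^2\big)\Big).
\end{equation}

\Step4 We find an $\F_j$-measurable $c_j$ with
\begin{equation}\label{sparse}
\nu\big(\1_{\cA_0}(G-c_j)^2\big)\le L^{2\vep}\big(\cD_x(G)+L^{-A}\big).
\end{equation}
Let $p_k=\nu(\cA_k|\F_j)$ and $k_0=\lceil A/\vep\rceil$. Where $p_0<L^{-A}$, take $c_j=0$; this contributes at most $L^{-A}$. Elsewhere there is a first $k<k_0$ with $p_{k+1}\le L^\vep p_k$, and we take $c_j=\nu(G\1_{\cA_k}|\F_j)/p_k$.

Consider the pair $(q,q')$ of Corollary~\ref{cor:pairs} with $\F=\F_j$. Let $\mathcal B$ be the event that $|q_p|+|q_p'|$ satisfies the inequalities (\ref{def:Ak}) with $k+1$ in place of $k$. Then $\mathcal B\in\cZ$ and $\cA_k\times\cA_k\subset\mathcal B\subset\cA_{k+1}\times\cA_{k+1}$. Take $\beta$ so large that $2^{k_0}C_4\kappa\tau^{-1/2}\le1/2$. On $\mathcal B$, the weight $n'$ of any clump in $q-q'$ satisfies $n'\le\frac12n'+\frac12\log\ell$. So $q-q'$ is $(\log\ell)$-tame.

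In Corollary~\ref{cor:pairs} with $n=\log\ell$, changing the signs in one part of the partition adds to $q$ the curl of a member of $\mathcal M$. Here $\mathcal M$ is the set of integer $1$-forms supported in $Q_{J+1}$ whose $\ell^1$ norm and support diameter are at most $b=(\log\ell)^C$. Put
\[
\Xi(q)=\sum_{m\in\mathcal M}\big(G(q+\dd m)-G(q)\big)^2 .
\]
Write each local variance as a double sum over signs and bound one of the two probabilities by $1$. The corollary then gives
\[
2p_k\,\nu\big(\1_{\cA_k}(G-c_j)^2\big|\F_j\big)\le\E\big[\1_{\mathcal B}(G(q)-G(q'))^2\big|\F_j\big]
\le8\,\E[\1_{\mathcal B}\Xi(q)|\F_j]\le8p_{k+1}\,\nu(\Xi|\F_j).
\]
So the left-hand side of (\ref{sparse}) is at most $4L^\vep\nu(\Xi)+L^{-A}$.

We have $b\le(\log\log L)^C$, and hence $\#\mathcal M=L^{o(1)}$. By Proposition~\ref{prop:peierls}, with probability at least $1-L^{-A}$ we have $|\ip q{\dd\delta_e}_*|\le(\log L)^{2/3}$ for all $e$. For such $q$, adding $m\in\mathcal M$ one unit at a time changes $H$ by at most $b(\log L)^{2/3}+Kb^2=o(\log L)$. Thus $\nu(\Xi)\le L^{o(1)}(\cD_x(G)+L^{-A})$, which proves (\ref{sparse}).

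\Step5 Let $q,q'$ be the pair associated with $\F=\F_0$. A plaquette of $\psi$ prevents at most two indices from being clear. So if $q$ and $q'$ are both good, they belong to a common $\mathcal G_j$. Moreover $c_j(q)=c_j(q')$. Hence
\[
2\nu\big(\Var_\nu(G|\F_0)\big)=\E(G(q)-G(q'))^2\le4\sum_{j=1}^J\nu\big(\1_{\mathcal G_j}(G-c_j)^2\big)+40L^{-A}.
\]
The lemma follows from (\ref{reduce}) and (\ref{sparse}).
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:gas}]
Assume $\|G\|_\infty\le1$, and let $q,q'$ be independent with law $\nu$. By (\ref{trees}), at most $2\cdot4^ne^{C_1\kappa n}$ clumps of weight $n$ contain a given plaquette. Since $\kappa/\tau\to0$ as $\beta\to\infty$, Proposition~\ref{prop:peierls} shows that for large $\beta$ the difference $q-q'$ is $(\log L)$-tame with probability at least $1-L^{-A-1}$.

Apply Corollary~\ref{cor:pairs} with trivial $\F$ and $n=\log L$. Let $G_x$ be the conditional expectation of $G$ given the values of $q$ outside $B(x,\ell_0)$. It does not depend on the signs in $I_x$. So $\Var_xG$ is at most the corresponding conditional mean of $(G-G_x)^2$, and
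\[
2\Var_\nu(G)\le8\sum_x\nu\big((G-G_x)^2\big)+4L^{-A-1}.
\]
Now use Lemma~\ref{lem:block}, with a sufficiently small multiple of $\min\{\vep,1\}$ in place of $\vep$ and with $A+d+1$ in place of $A$. Since $\sum_x\cD_x\le C\ell^d\cD$, the theorem follows.
\end{proof}

\section{Relaxation and phase diffusion of Villain models}\label{sec:main}
We now return to the Langevin dynamics. Let $\mathsf Rf$ denote the average of $f$ over global rotations.

\begin{thm}\label{thm:wpi}
Let $d\ge3$, $\vep\in(0,1)$ and $A>0$. There is $\beta_0=\beta_0(d,\vep,A)$ such that, for $\beta\ge\beta_0$, large $L$, and every smooth $f$,
\begin{align}
\Var_\mu(f)&\le L^d\,\cE(f)+L^{-A}\|f\|_\infty^2,\label{wpi1}\\
\Var_\mu(f)&\le L^{2+\vep}\,\cE(f)+L^{-A}\|f\|_\infty^2\qquad\text{if $f$ is invariant}.\label{wpi2}
\end{align}
Moreover $M_*^2\ge1-C/\beta$, and the constant $L^d$ in {\rm(\ref{wpi1})} cannot be replaced by $(1-C/\beta)L^d$ if $C$ is large enough.
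\end{thm}
\begin{proof}
Proposition~\ref{prop:lift} and Theorem~\ref{thm:gas}, with $\vep/2$ in place of $\vep$, give (\ref{wpi2}). If $\mathsf Rg=0$, then Wirtinger's inequality on each rotation orbit gives
\begin{equation}\label{wirt}
\mu(|g|^2)\le\mu\Big(\Big|\sum_x\partial_xg\Big|^2\Big)\le N\cE(g).
\end{equation}
The decomposition $f=\mathsf Rf+(f-\mathsf Rf)$ is orthogonal both for the variance and for $\cE$, so (\ref{wpi1}) follows.

Long-range order is classical, but we need it in a free box and include the argument. For $x,y\in\Lambda$, let $c$ be the gradient with $\ip c{\nabla u}=u(x)-u(y)$ for all $u$. Then $\|c\|^2$ is the effective resistance between $x$ and $y$, which is at most $C$ since $d\ge3$. Choose an odd function $t$ on polymers with $t(\gamma)\equiv\ip c{m_\gamma}$ modulo $1$ and $|t(\gamma)|\le1/2$, and let $W=\sum_{\gamma\preceq q}t(\gamma)$. By Proposition~\ref{prop:lift}, $\theta(x)-\theta(y)\equiv\ip c{\nabla\phi}-2\pi W$ modulo $2\pi$. By Proposition~\ref{prop:polymer}, $\nu(W^2)\le2\nu(\cosh W-1)\le Ce^{-\tau/4}$. Hence $\mu(\cos(\theta(x)-\theta(y)))\ge1-C/\beta$. Averaging over $x,y$ gives the bound on $M_*$.

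Finally, $f=\operatorname{Re}M$ has $\Var_\mu(f)=M_*^2/2$ and $\cE(f)=1/(2N)$, which proves the last assertion.
\end{proof}

The time scale for phase diffusion is defined by the autocorrelation of the magnetization:
\begin{equation}\label{def:tL}
e^{-D_L}=\frac{\mu(\overline M\,T_NM)}{M_*^2},\qquad t_L=\frac{L^d}{2D_L}.
\end{equation}

\begin{thm}\label{thm:bm}
Let $d\ge3$ and $\beta\ge\beta_0(d)$. Then $1\le D_L\le1+C/\beta$. If $\theta_0$ has law $\mu$, the convergence {\rm(\ref{intro:bm})} holds in $C(\R_+,\mathbb C)$.
\end{thm}
\begin{proof}
Since $\mathsf RM=0$, (\ref{wirt}) shows that the normalized spectral measure of $M$ is supported in $[1/N,\infty)$. Its mean is $\cE(M)/M_*^2=1/(NM_*^2)$. By Jensen's inequality, $1\le D_L\le M_*^{-2}$.

Put $Y^L_t=M(\theta_{Nt})/M_*$. By the Lyons--Zheng decomposition \cite{LZ}, an increment of $M(\theta_t)$ under the stationary reversible law is half the difference of a forward and a backward martingale increment. Both have quadratic variation at rate $2\sum_x|\partial_xM|^2=2/N$. Hence $\E|Y^L_t-Y^L_s|^4\le C|t-s|^2$, and the laws of $Y^L$ are tight. Take a subsequence along which $Y^L$ converges in law to a continuous process $Y$ and $D_L\to D$.

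By (\ref{wpi2}) with $\vep=1/2$ and $A=1$, uniformly bounded invariant functions with Dirichlet form $O(1/N)$ have variance tending to zero. Applied to $|M|^2$, this shows that $|Y_t|=1$. Next, for $k\ge1$ and $t\ge0$, put $f=(M/M_*)^k$ and $u=\overline f\,T_{Nt}f$. The semigroup commutes with rotations, so $u$ is invariant. It is bounded, and $\cE(u)=O(1/N)$ because $\cE(T_{Nt}f)\le\cE(f)=O(1/N)$. Therefore
\[
\E\Big[\big(Y^L_{s+t}\overline{Y^L_s}\big)^k\,\Big|\,\theta_r,\ r\le Ns\Big]=u(\theta_{Ns})
\]
differs from a constant by $o(1)$ in $L^2$. By conjugation the same holds for negative Fourier modes. So $Y_{s+t}/Y_s$ is independent of $(Y_r)_{r\le s}$, and its law does not depend on $s$.

The continuous argument of $Y_t/Y_0$ is thus a L\'evy process independent of $Y_0$. It is symmetric, by the symmetry $\theta\mapsto-\theta$, and so it is a Brownian motion without drift. By (\ref{def:tL}), $\E[Y_1/Y_0]=e^{-D}$, so its variance at time $1$ is $2D$. By rotation invariance $Y_0$ is uniform. After time is rescaled by $1/(2D_L)$, every subsequential limit has the law in (\ref{intro:bm}).
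\end{proof}

A weak Poincar\'e inequality applies directly to initial laws with a moderate density. Our last theorem shows that it also controls almost all single initial configurations.

\begin{thm}\label{thm:tv}
Let $d\ge3$, $\vep\in(0,1)$ and $\beta\ge\beta_0(d,\vep)$. With $t=L^{d+2+\vep}$,
\[
\lim_{L\to\infty}\int\|T_t(\theta,\cdot)-\mu\|_{\rm TV}\,\mu(d\theta)=0 .
\]
\end{thm}
\begin{proof}
Let $A=d+1$, $s=L^{2+\vep/2}\log^2L$ and $\mathsf Tf=T_s\mathsf Rf-\mu(f)$. Differentiating the variance along the semigroup and using (\ref{wpi2}) gives $\|\mathsf Tf\|_{L^2(\mu)}^2\le2L^{-A}\|f\|_\infty^2$.

The little Grothendieck theorem \cite[Section~5]{Pisier} states that for a bounded operator $\mathsf T$ from the continuous functions on a compact space to a Hilbert space, there is a probability measure $\varrho$ with $\|\mathsf Tf\|^2\le\frac\pi2\|\mathsf T\|^2\varrho(f^2)$. In our case this extends to bounded Borel $f$, by approximation in $L^2(\mu+\varrho)$. Let $S$ be the set where the absolutely continuous part of $\varrho$ has density at most $L^A/16$, with a $\mu$-null carrier of the singular part removed. Then
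\[
\mu(S^c)\le16L^{-A},\qquad\|\mathsf T(\1_Sf)\|_{L^2(\mu)}\le\tfrac12\|f\|_{L^2(\mu)} .
\]

Let $f_0$ be the density of $T_1(\theta,\cdot)$ with respect to $\mu$. The functions $V$, $\sum_x(\partial_xV)^2$ and $\sum_x\partial_x^2V$ are $O(N)$, so the Feynman--Kac formula gives $f_0\le e^{O(N)}$, uniformly in $\theta$. Define $f_{j+1}=T_s\mathsf R(\1_Sf_j)$ and $g_j=f_j-\mu(f_j)$. Then $g_{j+1}=\mathsf T(\1_Sg_j)+\mu(f_j)\mathsf T\1_S$, and so
\[
\|g_j\|_{L^2(\mu)}\le2^{-j}e^{O(N)}+CL^{-A/2}.
\]
This tends to zero for some $j=O(N)$, and then $1+js\le t$. The function $f_j$ is dominated by the density of a uniformly rotated copy of $\theta_{1+js}$. The missing mass, averaged over $\theta\sim\mu$, is at most $j\mu(S^c)\to0$. This proves the theorem for a uniformly rotated copy of $\theta_t$.

Finally, the drift is invariant. So $\theta_t$ is obtained from the solution driven by the spatially centered noise through an independent rotation by a Gaussian angle of variance $2t/N$. Since $t/N\to\infty$, this angle tends to the uniform law in total variation.
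\end{proof}

\section{Polymer estimates}\label{sec:polymer}
This section proves Proposition~\ref{prop:polymer}. Both arguments adapt standard ones for the Villain model; compare \cite{FS82,DW}.

\subsection{Local primitives}
Let $m$ be the integer primitive of $\gamma$ that vanishes on the comb spanning tree of $\Lambda$. Each value of $m$ is a signed sum of values of $\gamma$ over distinct plaquettes, so $\|m\|_\infty\le|\gamma|$. Let $Q$ be the closed $1$-neighborhood, within $[1,L]^d$, of the smallest solid box containing the plaquettes of $\gamma$. Its diameter is at most $C|\gamma|$. If $Q$ meets two opposite faces of $[1,L]^d$, then $L\le C|\gamma|$ and we take $m_\gamma=m$.

Otherwise, let $\Sigma$ be the closure of $[1,L]^d\setminus Q$. This cubical complex retracts by deformation onto $\Sigma\cap Q$, which is either contractible or a sphere of dimension $d-1\ge2$. So $\Sigma$ is simply connected. It contains no plaquette of $\gamma$, and hence $m=\nabla f$ on $\Sigma$ for an integer function $f$. Normalize $f$ to vanish at a vertex of $\Sigma\cap Q$, so that $|f|\le C|\gamma|^2$ on $\Sigma\cap Q$, and extend it by zero. Then $m_\gamma=m-\nabla f$ is supported in $Q$ and has entries at most $C|\gamma|^2$.

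We make this choice for one member of each pair $\pm\gamma$ and set $m_{-\gamma}=-m_\gamma$. An edge lies in the support of at most $C^n$ primitives of polymers of weight $n$, so (\ref{bessel}) follows from Cauchy--Schwarz.

\subsection{Proof of Proposition~\ref{prop:polymer}(2)}
Call two polymers compatible if their supports are disjoint and nonadjacent. We use the Koteck\'y--Preiss theorem \cite{KP} in the form of \cite[Theorem~5.4]{FV}, which extends to summable families of activities by truncation. Suppose that $|z_\gamma|\le\bar z_\gamma$ and that, for each $\gamma$, the sum of $\bar z_{\gamma'}e^{|\gamma'|}$ over the $\gamma'$ incompatible with $\gamma$ is at most $|\gamma|$. Then the sum of $\prod z_\gamma$ over all compatible families equals
\[
\exp\sum_X\mathsf u(X)\prod_{\gamma\in X}z_\gamma .
\]
Here $X$ runs over the nonempty finite sequences of polymers, and the real coefficient $\mathsf u(X)$ depends only on the incompatibility graph of $X$. Moreover, if $n_\gamma(X)$ is the multiplicity of $\gamma$ in $X$, then
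\begin{equation}\label{KP}
\sum_X|\mathsf u(X)|\,n_\gamma(X)\prod_{\gamma'\in X}\bar z_{\gamma'}\le\bar z_\gamma e^{|\gamma|}.
\end{equation}
For large $\beta$ the hypothesis holds with $\bar z_\gamma=e^{-(\tau-1)|\gamma|}$.

The quadratic form $H(q)-2\tau\|q\|^2$ is nonnegative on real closed $2$-forms. So there is a centered Gaussian vector $\xi$ with $\E e^{i\ip\xi q}=e^{-H(q)+2\tau\|q\|^2}$. It follows that
\[
\sum_{q\in\cQ}\exp\Big(-H(q)+\sum_{\gamma\preceq q}t(\gamma)\Big)=\E\,\mathcal Z(\xi,t),
\]
where $\mathcal Z(\xi,t)$ is the polymer partition function with activities
$z_\gamma=\exp(-2\tau\|\gamma\|^2+i\ip\xi\gamma+t(\gamma))$.
Write $t(X)$, $|X|$, $\|X\|^2$ and $\ip\xi X$ for the sums of the corresponding quantities over the members of $X$. Pairing $X$ with $-X$, we find that $\mathcal Z(\xi,0)>0$ and that
\[
\log|\mathcal Z(\xi,t)|=\sum_X\mathsf u(X)\,e^{-2\tau\|X\|^2}\cos\ip\xi X\,\cosh t(X).
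\]
We have $\|X\|^2\ge|X|$ and
$\cosh t(X)-1\le t(X)^2e^{\tau|X|}\le e^{(\tau+1)|X|}\sum_{\gamma\in X}t(\gamma)^2$.
So (\ref{KP}) gives
\[
|\mathcal Z(\xi,t)|\le\mathcal Z(\xi,0)\exp\sum_\gamma e^{-(\tau-2)|\gamma|}t(\gamma)^2 .
\]
Taking expectations and dividing by $\E\mathcal Z(\xi,0)=\sum_qe^{-H(q)}$ completes the proof.\qed

\end{document}
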